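\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dia}[1]{\langle #1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}

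\begin{document}

\title{Degrees and Heights of Algebraic Points on $X_1(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an elliptic curve over a number field of degree $d$, having a
rational point of prime order $p$. The bounds for $p$ due to Merel and
Oesterl\'e are exponential in $d$. We show that $p \ll_\eps d^{3/2+\eps}$.
We deduce this from an effective height bound: if $p$ is large, then every
non-cuspidal point on $X_1(p)$ of degree $d \le p^{1-\eps}$ has a $j$-invariant
of logarithmic height at most $p^\eps d(d+p^{2/3})$. Along the way we determine
the nef threshold of the diagonal of $X_1(p)\times X_1(p)$, up to a factor
$p^\eps$.
\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be a prime and let $X_1(p)/\Q$ be the modular curve whose non-cuspidal
points classify pairs $(E,P)$, with $E$ an elliptic curve and $P$ a point of
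order $p$. The \textbf{degree} of $x \in X_1(p)(\overline{\Q})$ is
$[\Q(x):\Q]$. The \textbf{height} $h(x)$ is the absolute logarithmic Weil height
of $j(x)\in\PP^1(\overline{\Q})$. We call $p$ a \textbf{torsion prime in degree
$d$} if some elliptic curve over a number field of degree $d$ has a rational
point of order $p$.

There are good criteria for a curve to have finitely many points of a given
degree. Khawaja and Siksek \cite{KS} give several, which apply to primitive
points even beyond the gonality, and use them to study modular curves. For
$X_1(p)$, finiteness holds in all degrees up to a constant multiple of $p^2$, by
Frey \cite{Frey} and Abramovich \cite{Abr}. When the Jacobian has positive rank,
such results rely on an ineffective theorem of Faltings, and they do not say
whether the finite sets in question contain anything besides cusps. On that
question the best bound in the literature is the following
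\cite{Merel}, \cite[Section 6]{DKSS}.

\begin{thm}[Merel and Oesterl\'e]
If $p$ is a torsion prime in degree $d$, then $p \le (3^{d/2}+1)^2$.
\end{thm}

This excludes non-cuspidal points only in degrees $O(\log p)$. A bound
polynomial in $d$ has long been conjectured; see \cite{CCS}. Hindry and Silverman
\cite{HS} obtain one for elliptic curves with integral $j$-invariant. Derickx and
Stoll \cite{DS} show that $p \le 3d+1$ for large $d$, assuming conjectures on the
sparsity of newforms with unexpectedly large analytic rank. Our main theorem is
unconditional.

\begin{thm}\label{thm:main}
For each $\eps>0$ there is an effectively computable $C(\eps)$ such that every
torsion prime $p$ in degree $d$ satisfies
\[
	p \; \le \; C(\eps)\, d^{3/2+\eps}.
\]
Equivalently, every non-cuspidal point on $X_1(p)$ has degree
$\gg_\eps p^{2/3-\eps}$.
\end{thm}

\begin{example}\label{ex:CM}
If $p \equiv 1 \pmod 3$ then $X_1(p)$ has a point of degree $(p-1)/3$ with $j=0$
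\cite[Section 1]{DS}. Thus $3/2$ cannot be replaced by a number less than $1$.
\end{example}

We do not reach the conjectural exponent $1$, and we do not treat points of
composite order. However, the height bound behind Theorem~\ref{thm:main} is valid
almost up to the degree of the points in Example~\ref{ex:CM}.

\begin{thm}\label{thm:height}
Let $0<\eps<1$ and let $p$ be sufficiently large in terms of $\eps$. Let $x$ be a
non-cuspidal point on $X_1(p)$ of degree $d \le p^{1-\eps}$. Then
\[
	h(x) \; \le \; p^{\eps}\, d\,(d+p^{2/3}).
\]
\end{thm}

The closest earlier result we know is due to Parent \cite{Parent}, who bounds the
height of quadratic points on $X_0(p)$ not arising from $X_0^+(p)$ by
$O(p^5\log p)$, assuming a conjecture of Brumer.

Theorem~\ref{thm:height} depends in turn on a geometric statement. Write
$X=X_1(p)$, and $G=(\Z/p\Z)^\times/\{\pm1\}$. For $n \ge 1$ and $a \in G$, let
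$\Gamma(n,a)\subset X\times X$ be the irreducible curve of pairs
$((E,P),(E/B,aP))$, where $B$ is cyclic of order $n$ and $P \notin B$. Let $F$ be
the sum of a horizontal and a vertical fibre of $X \times X$, and for a curve $C$
on this surface put $\deg C=C\cdot F$.

\begin{thm}\label{thm:nef}
Let $1 \le N \le p^2$, let $\cN$ be a set of integers in $[N,2N)$ prime to $p$,
and let $a \in G$. Then every irreducible curve $C \subset (X\times X)_\C$
satisfies
\[
	\sum_{n \in \cN} C\cdot\Gamma(n,a) \; \ll_\eps \; p^\eps N(p+N) \deg C .
\]
\end{thm}

\begin{example}
The diagonal is $\Delta=\Gamma(1,1)$. If $\beta F-\Delta$ is nef then its square
is non-negative, so $\beta \ge 1+\sqrt{g}$, where $g \sim p^2/24$ is the genus.
By Theorem~\ref{thm:nef} the least such $\beta$ is $g^{1/2+o(1)}$. See \cite{FM}
for the corresponding problem on very general curves.
\end{example}

We outline the proof of Theorem~\ref{thm:height}. Let $D$ be the Galois orbit of
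$x$. By a theorem of Kato, the class of $D$ in the Jacobian involves only
newforms with $L(f,1)=0$. Together with Mumford's gap principle \cite{Mumford},
this leaves two possibilities. Either $D$ has small N\'eron--Tate height, so that
the conjugates of $x$ have large arithmetic intersections with one another, or
$D$ has large intersections with its Hecke translates of degree at least about
$\sqrt{p}$. In both cases we bound $h(x)$ using functions on $X \times X$ that
vanish to high order along Hecke curves. The main point is that when all
conjugates of $x$ are used at once, the cost of differentiating is governed by
the N\'eron--Tate height of $D$ rather than that of $x$.

Several of the ideas involved are borrowed. Auxiliary sections on the square of a
curve come from Vojta \cite{Vojta}, interpolation determinants from Laurent
\cite{Laurent}, and the use of automorphisms to multiply the available points
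from Bombieri, van der Poorten and Vaaler \cite{BPV}. Playing an upper bound for
the height against a lower bound is the strategy of Bilu and Parent \cite{BP}.
Lemma~\ref{lem:rigid} adapts Edixhoven's characterization of Hecke curves
\cite{Edixhoven}. Intersections with Hecke curves are bounded by a different,
hyperbolic, method in the work of Bakker and Tsimerman \cite{BT}.

Here is the plan of the paper. Section~\ref{sec:heights} contains the estimates
for heights that we need. In Section~\ref{sec:main} we show that points of low
degree have large height, and deduce Theorem~\ref{thm:main} from
Theorem~\ref{thm:height}. Section~\ref{sec:nef} proves Theorem~\ref{thm:nef},
which serves as the zero estimate for the determinant of Section~\ref{sec:det}.
Kato's theorem enters in Section~\ref{sec:Kato}, and
Theorem~\ref{thm:height} is proved in Section~\ref{sec:height}.

Throughout, $p$ is large, $J$ is the Jacobian of $X$, and
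\[
	L=\log p, \qquad M=\deg(j)=(p^2-1)/2 .
\]
Implied constants depend at most on the small parameters $\eps$ and $\delta$.
Unless otherwise stated, $o(1)$ refers to $p \rightarrow \infty$.

\section{Heights on $X_1(p)$}\label{sec:heights}

Let $\cX$ be the normalization of $\PP^1_\Z$ in $X$, with the non-reduced
component of the fibre at $p$ removed. We recall the following from \cite{DR} and
\cite[Chapter 13]{KM}. The scheme $\cX$ classifies generalized elliptic curves
with a point of exact order $p$ in every fibre whose multiples meet every
component. It is smooth over $\Z$ with geometrically irreducible fibres, and
proper over $\Z[1/p]$. There are $(p-1)/2$ cusps of width $1$ and $(p-1)/2$ of
width $p$. The latter are the \textbf{rational cusps}, and they give disjoint
sections of $\cX$. Along a cusp $c$ of width $e_c$, the Tate curve gives a formal
parameter $t$ with $t^{e_c}=q$. We call a point \textbf{good} if it extends to an
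integral point of $\cX$.

We write $\sum_v$ for a sum over the places of a sufficiently large number field
$K$, with weights $[K_v:\Q_v]/[K:\Q]$. Let $x \ne y$ be good. For finite $v$, let
$\lambda_v(x,y)$ be their intersection multiplicity on $\cX$. This is $0$ if their
reductions differ, and otherwise is $-\log|u(y)|_v$, where $u$ is a local
equation for the section $x$.

For infinite $v$ we take $\lambda_v$ to be the following Green function $\lambda$
on $X(\C)$. Let $\mu$ be $1/M$ times the pull-back of the uniform probability
measure on $|j|=1$. Then $\lambda$ is the symmetric function satisfying
$-dd^c\lambda(\cdot,y)=\delta_y-\mu$ and $\int\lambda(\cdot,y)\,d\mu=0$,
normalized so that for non-zero rational functions $f$,
\begin{equation}\label{eqn:Jensen}
	\log|f(x)| \; = \; \int \log|f|\,d\mu \, - \, \lambda(x,\divv f).
\end{equation}
A \textbf{standard disc} is a connected component of one of the sets $|j|<1/2$,
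$|j-1728|<1$, $|j|>2000$ in $X(\C)$. It is identified with the unit disc by a
coordinate $z$ for which $z^e$ is $2j$, $j-1728$, $2000/j$ respectively. Here $e$
is $3$, $2$, or the width of the cusp at the centre.

\begin{lem}\label{lem:Green}
The function $\lambda$ has the following properties.
\begin{enumerate}[(a)]
\item $\lambda(x,j^*\alpha)=\log^+|j(x)|+\log^+|\alpha|-\log|j(x)-\alpha|$ for
$\alpha\in\C$, and $\lambda(x,j^*\infty)=\log^+|j(x)|$.
\item $\lambda(x,y) \ge -O(L/M)$ for all $x$, $y$.
\item If $x$, $y$ lie in the same standard disc, then
\[
	\lambda(x,y) \; \ge \;
	\log\left|\frac{1-z(x)\overline{z(y)}}{z(x)-z(y)}\right|-O(L/M).
\]
\item Let $A$ be a set of cusps. Then $\sum_{c\in A}e_c\lambda(x,c)$ is
$\log|j(x)|+O(L)$ if $x$ lies in the standard disc about a cusp of $A$, and is
$O(L)$ otherwise.
\end{enumerate}
\end{lem}
\begin{proof}
In (a), both sides have the same Laplacian and have mean zero for $\mu$.

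For (b), let $K_t$ be the heat kernel of $\Gamma_1(p)\backslash\HH$, which has
area $V=\pi M/3$. The Green function for the normalized hyperbolic measure is
\[
	\lambda_0(x,y)=2\pi\int_0^\infty (K_t(x,y)-1/V)\,dt .
\]
Both measures are pulled back from the $j$-line, so
$\lambda-\lambda_0=(\psi(j(x))+\psi(j(y)))/M$ for a continuous function $\psi$ on
$\C$ independent of $p$. Suppose $|j(x)|=|j(y)|=1$. Then $K_1(x,x)$ and $K_1(y,y)$
are $O(1)$, by comparison with level one. Selberg's bound $3/16$ for the spectral
gap \cite{Selberg} gives $K_t(x,y)-1/V\ll e^{-3t/16}$ for $t\ge1$. Using this for
$t \ge 11L$, and $K_t\ge0$ for $t\le 11L$, we obtain (b) for such $x$, $y$. The
general case follows from the minimum principle, since $\lambda$ is superharmonic
in each variable away from $|j|=1$.

The difference between $\lambda(\cdot,y)$ and the Green function of the disc is
harmonic, so (c) follows from (b) and the minimum principle. Taking $y$ to be a
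cusp in (c), and using (b), gives the lower bound in (d). The upper bound follows
from (a) and the lower bound for the complement of $A$.
\end{proof}

Given a local parameter $t \in K(X)$ at a good point $x$, put
\[
	\lambda_v(x,x)=\lim_{y\rightarrow x}\big(\lambda_v(x,y)+\log|t(y)|_v\big).
\]
For finite $v$ this is the logarithm of the norm of $dt$ in $x^*\Omega_{\cX}$.
For good $x$, $y$ we define $x\cdot y=\sum_v\lambda_v(x,y)$. By the product
formula $x \cdot x$ is independent of $t$.

By the Manin--Drinfeld theorem, the class of $x-c$ in $J(\overline{\Q})\otimes\R$
is independent of the cusp $c$, and we denote it simply by $x$. We write
$\langle\cdot,\cdot\rangle$ for the N\'eron--Tate pairing and $|\cdot|$ for its
norm. All these notations are extended linearly to divisors. The next lemma is a
form of Mumford's identity.

\begin{lem}\label{lem:Mumford}
There is a constant $\kappa=O(L/M)$ such that
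\[
	\langle x,y\rangle \; = \; \frac{h(x)+h(y)}{M}+\kappa-x\cdot y
\]
for all good $x$, $y$ with $x$ non-cuspidal. In particular, if $x\ne y$ then
\begin{equation}\label{eqn:gap}
	\langle x,y\rangle \; \le \; \frac{h(x)+h(y)+O(L)}{M}.
\end{equation}
\end{lem}
\begin{proof}
Let $c$ be a rational cusp, and choose $u \in \Q(X)$ with divisor
$n(Mc-j^*\infty)$, $n\ge1$. For every $v$, the quantity
\[
	nM\lambda_v(x,c)-n\log^+|j(x)|_v+\log|u(x)|_v
\]
is independent of the good point $x \ne c$. This follows from \eqref{eqn:Jensen}
at infinite places, and from the irreducibility of the fibres of $\cX$ at finite
places. Summing over $v$ gives $x\cdot c=h(x)/M+\kappa_c$ for a constant
$\kappa_c$. (If $x$ is a cusp, apply the product formula to $u/j^n$.) Taking $x$
to be another rational cusp $c'$ shows that $\kappa_c=\lambda(c,c')=\kappa_{c'}$.
Call this common value $\kappa$. Lemma~\ref{lem:Green}(d), with $x=c$ and $A$ the
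other rational cusps, gives $\kappa=O(L/M)$.

The scheme $\cX_{\OO_K}$ is open in a regular proper model, on which all good
points meet the same component of each fibre. Hence no vertical correction is
needed in the Faltings--Hriljac formula \cite[Sections 3--5]{Gross}, and
$\langle x,y\rangle=-(x-c)\cdot(y-c')$. Expanding gives the identity. For
\eqref{eqn:gap} use Lemma~\ref{lem:Green}(b), and $\lambda_v\ge0$ at finite
places.
\end{proof}

For a function $f$ over $\overline{K}_v$ with poles only at cusps, let $\|f\|_v$
be the supremum of $|f|_v$ over the set $|j|_v=1$. For finite $v$ we restrict the
supremum to integral points of $\cX$. We use the same notation for functions of
several variables.

\begin{lem}\label{lem:Schwarz}
Let $x$ be good and non-cuspidal, with local parameter $t$. Let $Z$ be an
effective divisor supported on good non-cuspidal points other than $x$. Suppose
$\divv f\ge Z+ex-k\,j^*\infty$, where $e$, $k \ge 0$. Then
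\[
	\log|(f/t^e)(x)|_v \; \le \;
	\log\|f\|_v+k\log^+|j(x)|_v-\lambda_v(x,Z+ex)+O(kL),
\]
and the error term may be omitted for finite $v$.
\end{lem}
\begin{proof}
For infinite $v$ use \eqref{eqn:Jensen}, and apply Lemma~\ref{lem:Green}(b) to
the remaining points of $\divv f+k\,j^*\infty$, of which there are at most $kM$.
For finite $v$, scale $f$ to be a unit at the generic point of the special fibre.
Then $\|f\|_v\ge1$, and $f$ is a section of $j^*\OO(k)$ on $\cX$ whose divisor
contains the closure of $Z+ex$. The inequality follows.
\end{proof}

We write $\dia{a}$ for the diamond operator $(E,P)\mapsto(E,aP)$.

\begin{lem}\label{lem:adjunction}
Let $x$ be good with $j(x)\ne 0$, $1728$, $\infty$. Let $A\subset G$ contain $1$
and no element of order $2$ or $3$. Then
\[
	\sum_{a\in A}\langle x,\dia{a}x\rangle \; \ge \;
	\big(1/6-O(1/p)\big)\,h(x)-O(L).
\]
\end{lem}
\begin{proof}
We use the parameter $j-j(x)$, and abbreviate $j(x)$ to $j$. If $x$ reduces to a
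cusp $c$ at $v$, or lies in the standard disc about $c$, put $b_v=1/e_c$.
Otherwise put $b_v=0$. We claim that
\begin{equation}\label{eqn:local}
	\sum_{a\in A}\lambda_v(x,\dia{a}x) \le
	\log\big|p\,j^{2/3}(j-1728)^{1/2}\big|_v-\big(\tfrac16-b_v\big)\log^+|j|_v+O(L),
\end{equation}
with no error term for finite $v$.

If $\dia{a}$ fixes a geometric point of $\cX$ then multiplication by $a$ on $P$ is
induced by an automorphism of the curve, and so $a$ has order at most $3$. Hence
for finite $v$ only $a=1$ contributes. The form
\[
	\frac{(dj)^6}{p^6j^4(j-1728)^3} \; = \; \eta^{24}\left(\frac{dq}{pq}\right)^6
\]
has divisor $\sum_c(e_c-6)c$ on $\cX$. Indeed it has no vertical component, as
its expansion at a rational cusp is $(t^p+\cdots)(dt/t)^6$. This gives equality in
\eqref{eqn:local}.

For infinite $v$, Lemma~\ref{lem:Green}(a) shows that the left-hand side of
\eqref{eqn:local} is $2\log^+|j|-\sum_y\lambda(x,y)$, where $y$ runs through the
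points above $j$ other than the $\dia{a}x$, $a \in A$. If $x$ lies in a standard
disc, these include the other $e-1$ points of that disc above $j$, because no
$a \ne 1$ in $A$ fixes the centre. By Lemma~\ref{lem:Green}(c) those points
contribute at least $-(e-1)\log|z(x)|-O(L)$ to the sum. Applying
Lemma~\ref{lem:Green}(b) to all other $y$ proves the claim.

By Lemma~\ref{lem:Mumford}, the sum of $p\,(x\cdot c)$ over the rational cusps is
$h(x)p/(p+1)+O(L)$. By Lemma~\ref{lem:Green}(d) and its evident analogue at finite
places, the places with $b_v=1$ therefore contribute $O(h(x)/p+L)$ to $h(x)$. Thus
$\sum_v b_v\log^+|j|_v\ll h(x)/p+L$. Now sum \eqref{eqn:local} over $v$, and apply
the product formula and Lemma~\ref{lem:Mumford}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We shall use two known bounds for torsion, from \cite{David} and
\cite{Silverberg}.

\begin{thm}[David; Silverberg]\label{thm:David}
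Let $E$ be an elliptic curve over a number field of degree $d$ with a rational
point of order $p$. Then $p\ll (1+h(j(E)))\,d\log(3d)$. If $E$ has complex
multiplication then $p\ll d$.
\end{thm}

\begin{prop}\label{prop:large}
Let $x=(E,P)$ have degree $d\le p^{1-\eps}$, with $p$ large. Then $E$ does not
have complex multiplication, the image of $x$ under any isogeny of degree prime
to $p$ is good, and
\begin{equation}\label{eqn:large}
	h(x) \; \gg \; p^2/d .
\end{equation}
\end{prop}
\begin{proof}
The first assertion follows from Theorem~\ref{thm:David}. At a place above $p$,
the curve $E$ becomes semistable over a field of absolute ramification index at
most $6d<p-1$. The formal group over that field has no $p$-torsion, so $P$ has
non-zero reduction in the N\'eron model. This property is preserved by isogenies
of degree prime to $p$, which proves the second assertion.

Write $h=h(x)$. For each rational cusp $c$ we have $x\cdot c=(h+O(L))/M$. If $x$
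meets some such $c$ at a finite place, then $x\cdot c\ge (\log 2)/d-O(L/M)$, and
\eqref{eqn:large} follows. Suppose it does not, and let $D \subset X(\C)$ be the
Galois orbit of $x$. Then
\begin{equation}\label{eqn:archcusp}
	\sum_{y\in D}\lambda(y,c) \; = \; d\,(h+O(L))/M
\end{equation}
for each rational cusp $c$. By Lemma~\ref{lem:Green}(b), every term is
$O(d(h+L)/M)$. By Lemma~\ref{lem:Green}(d), the sum of $p\lambda(y,c)$ over the
rational cusps differs by $O(L)$ from a single one of its terms, and so is
$O(dh/p+L)$. Multiplying \eqref{eqn:archcusp} by $p/d$ and summing over $c$, we
obtain $h\ll dh/p+L$. Hence $h\ll L$, and Theorem~\ref{thm:David} gives
$p\ll dL^2$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We assume Theorem~\ref{thm:height}. Let $\eps<1/3$, let $p$ be large, and let $x$
be non-cuspidal of degree $d\le p^{2/3}$. Then
$p^2/d\ll h(x)\le 2dp^{2/3+\eps}$, and so $d\gg p^{2/3-\eps/2}$.
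\end{proof}

\section{Proof of Theorem~\ref{thm:nef}}\label{sec:nef}

Let $C_n$ be the correspondence with graph $\Gamma(n,1)$, and $T_n$ the usual
Hecke correspondence. We have
\begin{equation}\label{eqn:Hecke}
	T_n=\sum_{r^2\mid n,\; p\nmid r}\dia{r}C_{n/r^2}, \qquad
	T_mT_n=\sum_{e\mid(m,n),\; p\nmid e}e\dia{e}T_{mn/e^2}.
\end{equation}
For $p\nmid n$ the transpose of $C_n$ is $\dia{n}^{-1}C_n$. A divisor $C$ on
$X\times X$ induces an endomorphism $\phi_C$ of $S_2(\Gamma_1(p))$. If $C$, $C'$
have bidegrees $(e_1,e_2)$, $(e_1',e_2')$, the Lefschetz formula reads
\begin{equation}\label{eqn:Lefschetz}
	C\cdot C' \; = \; e_1e_2'+e_2e_1'-2\re\Tr(\phi_C\phi_{C'}^*).
\end{equation}
We write $\|\phi\|^2=\Tr(\phi\phi^*)$. A curve is \textbf{special} if it is the
closure of the image of the graph in $\HH\times\HH$ of an element of
$\PGL_2(\Q)^+$.

\begin{lem}\label{lem:rigid}
Let $C$ be an irreducible curve which is not special, or has $\deg C\ge p^2$.
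Then $\|\phi_C\|\ll p^\eps\deg C$.
\end{lem}
\begin{proof}
Adjunction gives $C^2\ge-2-(2g-2)\deg C$. With \eqref{eqn:Lefschetz} this settles
the case $\deg C\ge p^2$. Fibres have $\phi_C=0$. So suppose $\deg C<p^2$ and that
$C$ is neither special nor a fibre.

Let $\tilde{C}$ be an irreducible analytic component of the preimage of $C$ in
$\HH\times\HH$. Let $\cG$ and $\cG_0$ be its stabilizers in $(\PGL_2(\Q)^+)^2$ and
$\Gamma_1(p)^2$. Each projection of $\cG_0$ has index at most $M\deg C<p^4$ in
$\PSL_2(\Z)$, and so is Zariski dense.

We claim that $\cG$ is discrete. Otherwise the Lie algebra of its closure is a
non-zero subalgebra of $\mathfrak{sl}_2(\R)^2$ normalized by $\cG_0$. Its
projections to the factors, and its intersections with them, are then ideals. It
does not contain a factor, as $C$ is not a fibre. Hence it is the graph of an
automorphism. The corresponding group has just one orbit of real dimension at
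most $2$, namely the graph of an isometry of $\HH$, and this must be $\tilde C$.
The isometry is holomorphic and commensurates $\PSL_2(\Z)$, so $C$ is special.
This proves the claim. Since $\cG$ acts faithfully on $\tilde{C}$, and
$\cG_0\backslash\tilde{C}$ has finite area, the index $[\cG:\cG_0]$ is finite.

Let $\Gamma'$ be the first projection of $\cG_0$. If $\Gamma'$ lies in a Borel
subgroup modulo each prime $\ell$ of some set, then $\prod(\ell+1)<p^4$. We may
therefore choose a prime $\ell\ll L^2$ modulo which it does not. Then the standard
vertex is the only point of the Bruhat--Tits tree of $\PGL_2(\Q_\ell)$ fixed by
$\Gamma'$. The first projection of $\cG$ contains $\Gamma'$ with finite index, so
it has a finite orbit on the tree, and hence a fixed point. It follows that it
fixes the standard vertex.

For $i=1$, $2$ let $B_i=\dia{\ell}^{-i}C_{\ell^{2i}}$. A common component of
$B_i\circ C$ and $C\circ B_i$ would give an element of $\cG$ whose first
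coordinate moves the standard vertex through a distance $2i$. There is therefore
no such component, and
\begin{equation}\label{eqn:nonneg}
	(B_i\circ C)\cdot(C\circ B_i) \; \ge \; 0 .
\end{equation}
The $B_i$ are self-adjoint, and
\[
	B_1=\dia{\ell}^{-1}T_\ell^2-(\ell+1), \qquad
	B_2=B_1^2-(\ell-1)B_1-\ell(\ell+1).
\]
They commute with every endomorphism of $J_\C$. To see this, note that no weight
$2$ newform of prime level has complex multiplication. The associated Galois
representations thus remain irreducible on open subgroups \cite{Ribet}. Two of
them that become isomorphic on an open subgroup are twists of each other, and so
have the same value of $a_\ell^2/\chi(\ell)$, where $\chi$ is the nebentypus.

Now \eqref{eqn:Lefschetz} and \eqref{eqn:nonneg} give
$\|B_i\phi_C\|\ll\ell^4\deg C$. If an eigenvalue of $B_1$ has absolute value less
than $1$, the corresponding eigenvalue of $B_2$ has absolute value at least $1$.
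Hence $\|\phi_C\|^2\le\|B_1\phi_C\|^2+\|B_2\phi_C\|^2$, and the lemma follows.
\end{proof}

For special curves we need two standard estimates. The first is the large sieve:
for each character $\chi$ modulo $p$,
\begin{equation}\label{eqn:sieve}
	\sum_{f}\Big|\sum_{m\le 2N}b_ma_m(f)\Big|^2 \; \ll \;
	p^\eps(p+N)\sum_{m \le 2N} m|b_m|^2,
\end{equation}
where $f$ runs through the newforms in $S_2(p,\chi)$. This is dual to
\cite[Theorem 5.1]{Iwaniec}, given that
$\int_{\Gamma_0(p)\backslash\HH}|f|^2dx\,dy\ll p^{1+\eps}$.

The second is the Eichler--Selberg trace formula \cite[Theorem 2.2]{SV}, which is
valid for all $n\ge1$. We multiply it by $\chi(b)$, sum over the even characters
$\chi$, and bound the class numbers trivially. For $p \nmid b$ this yields
\begin{equation}\label{eqn:trace}
	\Tr(\dia{b}T_n) \; = \; \frac{M}{12}\,\iota(n,b)
	+O\big(n^{1+\eps}+pn^{1/2+\eps}\nu(n,b)+p\,\nu'(n,b)\big).
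\end{equation}
Here $\iota(n,b)$ is $1$ if $n=r^2$ with $rb\equiv\pm1 \pmod p$, and $0$
otherwise, while
\[
	\nu(n,b)=\#\{t \in \Z : t^2<4n,\ p \mid 1-tb+nb^2\}, \qquad
	\nu'(n,b)=\!\!\sum_{\substack{uu'=n\\ ub\equiv\pm1 \ (p)}}\!\!\min(u,u').
\]
The error term is always $O(n^{1+\eps}+pn^{1/2+\eps})$.

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
Let $\cW=\sum_{n\in\cN}\Gamma(n,a)$ and $\omega=\phi_\cW$. By
\eqref{eqn:Lefschetz},
\[
	C\cdot\cW \; = \; O(N^2\deg C)-2\re\Tr(\phi_C\omega^*).
\]
By \eqref{eqn:Hecke}, the eigenvalue of $\omega$ on $f \in S_2(p,\chi)$ is
$\omega_f=\sum b_ma_m(f)$, with $b_m$ depending only on $\chi$ and
$|b_m|\le\sqrt{2N/m}$. So \eqref{eqn:sieve} gives
\begin{equation}\label{eqn:omega}
	\sum_{f\in S_2(p,\chi)}|\omega_f|^2 \; \ll \; p^\eps N^2(p+N).
\end{equation}
In particular $\|\omega\|\ll p^\eps N(p+N)$. By Cauchy--Schwarz and
Lemma~\ref{lem:rigid}, we may suppose that $C$ is special and $\deg C<p^2$.

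Such a curve is some $\Gamma(n',b)$, or the transpose of one, or the composite of
one of these with an Atkin--Lehner automorphism. Indeed, the two level structures
define oriented edges in the tree of $\PGL_2(\Q_p)$. We are in one of the first
two cases if the edges point the same way along the path containing them, and the
Atkin--Lehner automorphism reverses an edge.

In the Atkin--Lehner case, $\phi_C$ maps $S_2(p,\chi)$ to
$S_2(p,\overline{\chi})$ and has operator norm at most $\deg C$. Only the $O(p)$
newforms with $\chi^2=1$ contribute to the trace, and the required bound follows
from \eqref{eqn:omega} and Cauchy--Schwarz.

In the other two cases, suppose first that $p\mid n'$. Up to conjugation,
$\Tr(\phi_C\omega^*)$ is a sum over $n\in\cN$ of traces
$\Tr(\dia{b_n}C_{n'}C_n)$. By \eqref{eqn:Hecke} each is a sum of $O(p^\eps)$ terms
$\pm e\Tr(\dia{b'}T_m)$ with $p\mid m$ and $m\le nn'/e^2$. By \eqref{eqn:trace}
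the total is $\ll p^\eps N(Nn'+p\sqrt{Nn'})$. This suffices, as
$p\le n'\le\deg C$.

Finally suppose $p\nmid n'$. The graph of $\dia{b}T_n$, for $p\nmid n$, contains
$\Delta$ with multiplicity $\iota(n,b)$. Let $\tau(n,b)$ be the intersection number
of $\Delta$ with the rest of the graph. As $-\Delta^2=2g-2<M/6$, the number
$\tau(n,b)$ is bounded by the error term of \eqref{eqn:trace}. We claim that
\begin{equation}\label{eqn:tausum}
	\sum_{n_1\le N_1,\; p\nmid n_1}\tau(n_1n_2,b) \; \ll \; p^\eps n_2N_1(p+N_1)
\end{equation}
for $N_1$, $n_2\le 2p^2$ with $p\nmid n_2$. In the sum of the $\nu$, there are
$O(\sqrt{N_1n_2})$ values of $t$, and each determines $n_1$ modulo $p$. In the sum
of the $\nu'$, write $u=e_1v$ and $u'=e_2v'$ with $e_1e_2=n_2$ and $vv'=n_1$. Given
$e_1$ there are $O(1+N_1/p)$ values of $v$, and for each the sum of $u$ over
$v'\le N_1/v$ is at most $n_2N_1$. This proves \eqref{eqn:tausum}.

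Now $C\cdot\cW$ is the intersection number of $\Delta$ with $C^t\circ\cW$. By
\eqref{eqn:Hecke} this effective cycle is contained in the graph of
\[
	\sum_{e\mid n'}e\sum_{n_1\le 2N/e,\; p \nmid n_1}\dia{b_e}T_{n_1n'/e}
\]
for suitable $b_e$. Every irreducible curve other than $\Delta$ meets $\Delta$
non-negatively, and $\Delta^2<0$. Hence \eqref{eqn:tausum} gives
$C\cdot\cW\ll p^\eps n'N(p+N)$, as required.
\end{proof}

\section{An Interpolation Determinant}\label{sec:det}

For the rest of the paper $D$ is the Galois orbit of a non-cuspidal point of
degree $d\le p^{1-\eps}$ and height $h$. We regard $D$ both as a set and as a
divisor. Let $H \subset G$ be its stabilizer, and put $w=\#H$. As $G$ acts freely
on non-CM points, $w\le d$. We fix $\delta=\eps/100$.

\begin{prop}\label{prop:det}
Let $N$, $\cN$ be as in Theorem~\ref{thm:nef}, let $A\subset G$ satisfy
$\#A\le w$, and let $\cW=\sum_{a\in A}\sum_{n\in\cN}\Gamma(n,a)$. Let
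$\Omega\subset D\times D$ be disjoint from $\cW$, and write
\[
	\Omega_x=\sum_{y \,:\, (x,y)\in\Omega}y, \qquad
	\Omega^y=\sum_{x \,:\, (x,y)\in\Omega}x .
\]
Let $s>0$ and $k=wN(p+N)p^{\delta-2}+sd/(wp)$. Then
\begin{multline*}
	-\sum_{(x,y)\in\Omega}\langle\cW x,y\rangle \; \le \;
	\frac{s}{2}\Big(\sum_{x \in D}|\Omega_x|^2+\sum_{y \in D}|\Omega^y|^2\Big)
	+3kd^2h\\
	+O\left(\frac{w^2N^2(1+k)^2pL}{s^2}\right).
\end{multline*}
\end{prop}
\begin{proof}
By continuity we may take $s$ rational, and replace $k$ by a slightly larger
rational number. Let $m$ be a large integer such that $mk$ and $\sigma=ms$ are
integers. We shall let $m\rightarrow\infty$ with everything else fixed.

Put $R=[G:H]=(p-1)/2w$. Translating by a set of coset representatives, we obtain
a set $Z$ consisting of $R$ disjoint copies of $D$, and a set
$\tilde\Omega\subset Z\times Z$ consisting of $R$ copies of $\Omega$. The latter is
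still disjoint from $\cW$. At $x \in Z$ we use the local parameter $t_x=j-j(x)$.
Let
\[
	\cL \; = \; \OO\big(mk(j^*\infty\times X+X\times j^*\infty)-m\cW\big).
\]

\smallskip
\noindent\emph{Step 1: sections of $\cL$ have arbitrary jets.}
By Theorem~\ref{thm:nef}, $\beta F-\cW$ is nef for some
$\beta\ll wN(p+N)p^{\delta/2}$. Our choice of $k$ gives $kM>\beta+sRd$. Put
$Z_1=\sigma Z\times X$ and $Z_2=X\times\sigma Z$. For large $m$, each of
$\cL(-Z_1)$, $\cL(-Z_2)$, $\cL(-Z_1-Z_2)$ is the canonical bundle twisted by an
ample bundle. By Kodaira vanishing and the Koszul resolution, $H^0(\cL)$ surjects
onto $H^0(\cL|_{Z_1\cap Z_2})$. Thus the
\[
	\rho \; = \; R\sigma^2\,\#\Omega
\]
coefficients of $t_x^it_y^l$, for $(x,y)\in\tilde\Omega$ and $0\le i,l<\sigma$, are
linearly independent functionals on $H^0(\cL)$.

\smallskip
\noindent\emph{Step 2: $H^0(\cL)$ has a small basis.}
The bundle $j_*\OO_X$ splits over $\Q$ as $\bigoplus\OO(-e_i)$. Hence there are
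$b_1,\dotsc,b_M\in\Q(X)$, independent of $m$, such that the $b_ij^l$ with
$0\le l\le mk-e_i$ form a basis for $H^0(X,mk\,j^*\infty)$. We scale them so that
the modular forms $b_i\eta^{24e_i}$ have integral expansions at the rational cusps.
A section $f$ of $\cL$ is a linear combination of products of two basis elements,
subject to the condition that it vanishes to order $m$ along $\cW$. We express
this condition by linear equations.

The curve $\Gamma(n,a)$ is the image of a modular curve of index $M\deg C_n$. It
has a branch $t'=t^n$ through a pair of rational cusps. At this pair write
\[
	f\cdot(\eta(\tau)\eta(\tau'))^{24mk}=\sum_{n_1,n_2 \ge 0} c(n_1,n_2)\,t^{n_1}t'^{\,n_2}.
\]
If $f$ vanishes to order $i$ along the curve, then
$\sum\binom{n_2}{i}c(n_1,n_2)t^{n_1+nn_2}$ is the expansion of the $i$-th normal
derivative, which is a holomorphic modular form of weight $24mk+2i$. So $f$
vanishes to order $m$ if and only if, for each $i<m$, this series has no terms of
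degree at most $T=m(2k+1)M\deg C_n$. In total we have $O(wN^2p^2(1+k)m^2)$
equations with integer coefficients.

The form $b_ij^l\eta^{24mk}$ is a fixed form multiplied by powers of $E_4$ and
$\eta^{24}$. On $\im\tau=y\le1$ it is therefore bounded by $(C/y)^{12mk}$, with $C$
absolute, once $m$ is large. We apply Cauchy's estimate with $y=mk/T$, noting that
$k\ge1/p$, and use $\binom{n_2}{i}\le(eT/m)^m$. This shows that the coefficients
of our equations are at most $\exp(O(m(1+k)L))$. By the Bombieri--Vaaler form of
Siegel's lemma \cite{BV}, the solution space has an integral basis whose product
of sup norms is at most the product of the Euclidean norms of an independent set
of equations. This is at most $\exp(Bm^3)$, where
\[
	B \; \ll \; wN^2p^2(1+k)^2L .
\]
By Step 1 we can choose $f_1,\dotsc,f_\rho$ from this basis so that the
determinant $\Theta$ of their $\rho$ Taylor coefficients is non-zero.

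\smallskip
\noindent\emph{Step 3: the product formula.}
Introduce variables $z_{x,i}$, $z'_{y,l}\in X$, for $x$, $y\in Z$ and
$0\le i,l<\sigma$. Let
\[
	\Phi \; = \; \det\big(f_\alpha(z_{x,i},z'_{y,l})\big),
\]
with rows indexed by the $(x,y,i,l)$ having $(x,y)\in\tilde\Omega$. The functions
$b_i$ are independent of $m$, and $\rho$ grows like $m^2$. Hence Step 2 gives
$\sum_v\log\|\Phi\|_v\le Bm^3+o(m^3)$.

Let $r(x,x')$ be the number of $y$ for which both $(x,y)$ and $(x',y)$ lie in
$\tilde\Omega$. In the variable $z_{x,i}$, the poles of $\Phi$ are bounded by
$mk\sigma r(x,x)\,j^*\infty$. Moreover $\Phi$ vanishes
\begin{enumerate}[(i)]
\item to order $\sigma r(x,x')$ along $z_{x,i}=z_{x',i'}$, for any two distinct
variables $z$, because that many disjoint pairs of rows coincide there;
\item to the analogous order along $z'_{y,l}=z'_{y',l'}$;
\item to order $m$ along $(z_{x,i},z'_{y,l})\in\cW$, whenever
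$(x,y)\in\tilde\Omega$.
\end{enumerate}
Consider the point at which $z_{x,i}=x$ and $z'_{y,l}=y$ for all indices. The only
divisors in this list passing through it are those in (i) with $x=x'$ and those in
(ii) with $y=y'$. Divide $\Phi$ by the corresponding powers of
$t_x(z_{x,i})-t_x(z_{x,i'})$ and $t_y(z'_{y,l})-t_y(z'_{y,l'})$. This replaces the
rows by divided differences, so the value of the quotient at the point is
$\pm\Theta$.

We reach this value by specializing the variables one at a time, first the $z$ and
then the $z'$. At each step we divide by the power of the local parameter that (i)
or (ii) prescribes, in view of the variables already specialized to the same
point, and then evaluate. The bounds on the poles, and divisibility by the other
divisors in the list, are preserved. We estimate each step by
Lemma~\ref{lem:Schwarz}, which applies because the points of $\cW x$ are good. Each
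divisor in the list is used exactly once, when the later of its two variables is
specialized. The multiples of $j^*\infty$ add up to $2mk\rho$. Summing over the
steps and over $v$, we obtain
\begin{multline*}
	0=\sum_v\log|\Theta|_v \; \le \; Bm^3+2mk\rho\,(h+O(L))
	-Rm\sigma^2\sum_{(x,y)\in\Omega}\cW x\cdot y\\
	-\frac{R\sigma^3}{2}\Big(\sum_x\Omega_x\cdot\Omega_x+\sum_y\Omega^y\cdot\Omega^y\Big)
	+o(m^3).
\end{multline*}
Here we have replaced $\binom{\sigma}{2}$ by $\sigma^2/2$, at a cost of $o(m^3)$.
We have also used the invariance of $x\cdot y$ under $G$, which follows from
Lemma~\ref{lem:Mumford}. By \eqref{eqn:large} we have $L=o(h)$, so the same lemma
gives $x\cdot y\ge-\langle x,y\rangle$ for every pair of points occurring above.
Divide by $Rs^2m^3$ and let $m\rightarrow\infty$.
\end{proof}

\section{A Consequence of Kato's Theorem}\label{sec:Kato}

We shall need the following theorem \cite[Corollary 14.3]{Kato}.

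\begin{thm}[Kato]
Let $f \in S_2(\Gamma_1(p))$ be a newform with $L(f,1)\ne0$. Then the associated
quotient of $J$ has finitely many rational points.
\end{thm}

This section is devoted to the proof of the next proposition.

\begin{prop}\label{prop:Kato}
Suppose $|D|^2\ge d^2hp^{5\delta-1}$. Then there are $a\in G$, a number $N$ with
$p^{1/2-4\delta}\le N\le p^{1+2\delta}$, and a set $\cN\subset[N,2N)$ of integers
prime to $p$, such that
\[
	-\sum_{n\in\cN}\big\langle\dia{a}C_nD,\,D\big\rangle \; \gg \; N|D|^2/L ,
\]
and such that $\Gamma(n,b)$ is disjoint from $D\times D$ for all $n\in\cN$ and
$b\in G$.
\end{prop}

We first deal with the possibility that conjugate elliptic curves are isogenous.

\begin{lem}\label{lem:S}
There is a set $S$ of $O(L)$ primes, containing $p$, such that if the elliptic
curves underlying two points of $D$ are related by an isogeny of degree prime to
$S$, then they are isomorphic.
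\end{lem}
\begin{proof}
Let $(E,P)\in D$. The $\sigma\in\Gal(\overline{\Q}/\Q)$ for which $E^\sigma$ is
isogenous to $E$ by an isogeny of degree prime to $S$ form a group. It contains the
stabilizer of $j(E)$ with index at most $d$. If the index exceeds $1$, choose
$\sigma$ in the group moving $j(E)$, and add to $S$ a prime dividing the minimal
degree of an isogeny $E\rightarrow E^\sigma$. As $E$ does not have complex
multiplication, this removes $\sigma$ from the group, and so at least halves the
index. Start from $S=\{p\}$ and repeat.
\end{proof}

For the rest of this section $m$, $n$, $r$ and $k$ denote positive integers prime
to $S$. We put $\theta=d^2h/(M|D|^2)\ll p^{-1-5\delta}$, and then rescale the
N\'eron--Tate pairing so that $|D|=1$. For $u\in\R$ let
\[
	A_u \; = \; \sum_n \exp(-2\pi ne^{-u})\,\frac{T_n}{n} .
\]

\begin{lem}\label{lem:reflect}
We have $|A_{(1+\delta)L}D|=o(1)$. Moreover, there is some $u$ with
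$(1/2+\delta)L\le u\le(1/2+2\delta)L$ such that
\[
	|A_uD|^2-|A_{L-u}D|^2 \; \ge \;
	-O\Big(L^{-4/3}\int_{-\infty}^{(1/2+\delta)L}|A_{u'}D|^2\,du'\Big).
\]
\end{lem}
\begin{proof}
The $T_n$ are commuting normal operators on $J(\Q)\otimes\C$. We thus have an
orthogonal decomposition $D=\sum D_f$ indexed by newforms, and by Kato's theorem
only $f$ with $L(f,1)=0$ occur. Fix such an $f$, and let $\alpha(u)$ be the
eigenvalue of $A_u$ on $D_f$. Then
\begin{equation}\label{eqn:Mellin}
	\alpha(u) \; = \; \frac{1}{2\pi i}\int \hat\alpha(z)e^{zu}\,dz, \qquad
	\hat\alpha(z)=(2\pi)^{-z}\Gamma(z)L(f,1+z)E_f(z),
\end{equation}
where $E_f$ removes the Euler factors at $S$. As $L(f,1)=0$, we may integrate along
any vertical line with $\re z>-1$. The function $E_f$ is a product of factors
$1-\gamma\ell^{-1/2-z}$ with $|\gamma|\le1$, at most two for each $\ell\in S$.
Since $\#S\ll L$, we have $|E_f|\le p^{o(1)}$ on any fixed line with $\re z>-1/2$,
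and $E_f'/E_f\ll L^{2/3}$ on $\re z=0$.

On $\re z=-1/2+\delta/4$, the convexity bound gives
$L(f,1+z)\ll p^{1/2-\delta/8+o(1)}|z|^{O(1)}$. Hence
$\alpha((1+\delta)L)\ll p^{-\delta/4}$, which proves the first assertion.

The functional equation for $L(f,s)$ gives, for real $t$,
\[
	\hat\alpha(it) \; = \; \gamma_f\,\frac{E_f(it)}{\overline{E_f(it)}}\cdot
	p^{-it}\,\overline{\hat\alpha(it)}, \qquad |\gamma_f|=1 .
\]
Thus $\alpha$ is the image of $u\mapsto\overline{\alpha(L-u)}$ under a unitary
operator $U$ on $L^2(\R)$, given by a Fourier multiplier with derivative
$O(L^{2/3})$. The commutator of $U$ with multiplication by $e^{i\tau u}$ therefore
has norm $O(L^{2/3}|\tau|)$. Let $\xi(u)=\xi_0(u/L)$, where
$\xi_0:\R\rightarrow[0,1]$ is a fixed smooth function with compactly supported
derivative. Writing $\xi'$ as a Fourier integral, we see that the commutator of $U$
with multiplication by $\xi$ has norm $O(L^{-1/3})$. Consequently
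\begin{equation}\label{eqn:reflect}
	\int\xi(u)^2\big(|\alpha(u)|^2-|\alpha(L-u)|^2\big)\,du
	\; \ll \; L^{-1/3}\int_\R|\alpha|^2 .
\end{equation}
First take $\xi_0$ to be $0$ to the left of $1/2$, and $1$ to the right of
$1/2+\delta$. This shows that
$\int_\R|\alpha|^2\ll\int_{-\infty}^{(1/2+\delta)L}|\alpha|^2$. Next take $\xi_0\ne0$
supported in $[1/2+\delta,1/2+2\delta]$. Multiply \eqref{eqn:reflect} by $|D_f|^2$
and sum over $f$. The second assertion then holds on average over $u$, with weight
$\xi^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:Kato}]
Write $x\in D$ as $(\C/\Lambda_0,P)$. A lattice $\Lambda\subset\Q\Lambda_0$ that
agrees with $\Lambda_0$ at the primes of $S$ defines a point
$x_\Lambda=(\C/\Lambda,P)$. By Lemma~\ref{lem:S}, we have $x_\Lambda\in D$ only if
$\Lambda$ is a multiple of $\Lambda_0$ by a rational number whose class lies in
$H$. Call such $\Lambda$ \textbf{trivial}. In particular $\Gamma(n,b)$ is disjoint
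from $D\times D$ when $n>1$.

Let $B$ be a Hecke correspondence given by a sum over finitely many $\Lambda$. Let
$c(B)$ be the number of trivial lattices in the sum, and put
\[
	I(B) \; = \; \sum_{x\in D}\sum_\Lambda\max\big(0,-\langle x_\Lambda,D\rangle\big)
	\; \ge \; 0 .
\]
Suppose the cyclic isogenies occurring in $B$ have degree at most $n$. Then
$h(x_\Lambda)\ll h+\log 2n$, by Faltings' isogeny estimate. Applying
\eqref{eqn:gap} to the non-trivial lattices gives
\begin{equation}\label{eqn:cI}
	\langle BD,D\rangle \; = \; c(B)-I(B)+O(\theta\deg(B)\log 2n).
\end{equation}

Put $W(n)=\exp(-2\pi n/p^{1+\delta})/n$. Pairing $\dia{r}A_{(1+\delta)L}D$ with $D$
and using Lemma~\ref{lem:reflect}, we find that
\begin{equation}\label{eqn:first}
	\sum_nW(n)I(\dia{r}T_n) \; = \; \sum_nW(n)c(\dia{r}T_n)+o(1),
\end{equation}
uniformly in $r$. Here $c(\dia{r}T_n)\le1$, and it vanishes unless $n$ is a square.
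So \eqref{eqn:first} is at most $\zeta(2)+o(1)$. For $r=1$ it equals $c_0+o(1)$,
where $c_0=\sum c(T_n)/n$. We show next that small $n$ cannot account for all of
this. More precisely, with $Y=p^{1/2-3\delta}$, we claim that
\begin{equation}\label{eqn:second}
	\sum_{n\le Y}\frac{I(T_n)}{n} \; \le \; c_0-\frac14+o(1).
\end{equation}

Let $B_{m,n}$ be the sum over the $\Lambda$ for which $\Lambda+\Lambda_0$ contains
$\Lambda_0$ with index $m$ and $\Lambda$ with index $n$. Thus $B_{m,1}=T_m$ and
$B_{1,n}=T_n^*$. Counting the lattices containing $\Lambda+\Lambda_0$ gives
$T_n^*T_m=\sum_{k\mid(m,n)}\sigma_1(k)B_{m/k,n/k}$. For $0\le u\le(1/2+2\delta)L$ we
have $\theta e^{2u}L=o(1)$, and so by \eqref{eqn:cI},
\begin{equation}\label{eqn:square}
	|A_uD|^2 \; = \; \sum_{m,n}\frac{c(B_{m,n})-I(B_{m,n})}{mn}\,
	V\big((m+n)e^{-u}\big)+o(1),
\end{equation}
where $V(t)=\sum_k\sigma_1(k)k^{-2}e^{-2\pi kt}$. We have $c(B_{m,n})\le1$, and it
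vanishes unless $m$ and $n$ are both squares. Hence
\begin{equation}\label{eqn:trivial}
	\sum_{m,n}\frac{c(B_{m,n})}{mn} \; \le \; 2c_0-1+(\zeta(2)-1)^2
	\; < \; 2c_0-\frac12 .
\end{equation}
As $I\ge0$, it follows from \eqref{eqn:square} that $|A_uD|^2\ll L$ in this range.
For $u\le0$ the norm $|A_uD|$ decays rapidly. Thus the $u$ provided by
Lemma~\ref{lem:reflect} satisfies $|A_uD|^2-|A_{L-u}D|^2\ge-O(L^{2/3})$. That is,
\begin{equation}\label{eqn:difference}
	\sum_{m,n}\frac{I(B_{m,n})}{mn}\,v_{m+n} \; \le \;
	\sum_{m,n}\frac{c(B_{m,n})}{mn}\,v_{m+n}+O(L^{2/3}),
\end{equation}
where $v_i=V(ie^{-u})-V(ie^{u-L})$. Since $0\le-tV'(t)\ll1$, we have
$0\le v_i\ll L$. The Mellin transform of $V$ is
$(2\pi)^{-z}\Gamma(z)\zeta_S(1+z)\zeta_S(2+z)$, where $\zeta_S$ denotes $\zeta$ with
the Euler factors at $S$ removed. Moving the contour to $\re z=-1/2$ shows that,
for $i\le 2Y$,
\[
	v_i=v+o(1), \qquad
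	v=(2u-L)\,\zeta_S(2)\prod_{\ell\in S}(1-1/\ell) \; \gg \; L/\log L .
\]
On the right of \eqref{eqn:difference}, the terms with $m>Y$ or $n>Y$ contribute
$O(L/\sqrt{Y})$. On the left we keep only the terms $B_{n,1}$ and $B_{1,n}$ with
$1<n\le Y$. By \eqref{eqn:cI} these two families have the same total up to $o(1)$,
and $I(T_1)=0$. Dividing by $2v$ and using \eqref{eqn:trivial} proves
\eqref{eqn:second}.

Combining \eqref{eqn:first}, \eqref{eqn:second} and \eqref{eqn:Hecke}, and noting
that $W(r^2n)\le W(n)/r^2$, we obtain
\[
	\sum_r\frac{1}{r^2}\sum_{n>Y/r^2}W(n)I(\dia{r}C_n) \; \ge \; \frac14-o(1).
\]
By \eqref{eqn:first} the inner sum is at most $\zeta(2)+o(1)$, so the $r>20$
contribute less than $1/10$. The inner sum is therefore $\gg1$ for some $r\le20$.
The terms with $n>p^{1+2\delta}$ are negligible, because $I(\dia{r}C_n)\ll n^2$ by
\eqref{eqn:cI}. The remaining terms lie in $O(L)$ dyadic intervals. For one of
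these, say $[N,2N)$, we have $\sum I(\dia{r}C_n)\gg N/L$. As $c(\dia{r}C_n)=0$ and
$\theta N^2L=o(N/L)$, the proposition follows from \eqref{eqn:cI}.
\end{proof}

\section{Proof of Theorem~\ref{thm:height}}\label{sec:height}

\begin{proof}[Proof of Theorem~\ref{thm:height}]
We keep the notation of Section~\ref{sec:det}, and suppose that
\begin{equation}\label{eqn:suppose}
	h \; > \; p^\eps d\,(d+p^{2/3}).
\end{equation}
We apply Proposition~\ref{prop:det} twice, to bound $|D|$ first from below and then
from above.

Let $A \subset H$ be a set of representatives for $H$ modulo its $6$-torsion. As
$H$ is cyclic, $\#A\ge w/6$. For $x\in D$ write $Ax=\sum_{a\in A}\dia{a}x$. The
number $Q=|Ax|^2=|A^{-1}x|^2$ is independent of $x$. Applying
Lemma~\ref{lem:adjunction} to the sets $b^{-1}A$, for $b\in A$, gives $Q\gg wh$. In
Proposition~\ref{prop:det} take
\[
	N=1, \qquad \cN=\{1\}, \qquad
	\Omega=\{(x,y) : y\notin Ax\}, \qquad s=L\sqrt{\frac{wp}{dh}} .
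\]
By \eqref{eqn:large} we have $s\ll L\sqrt{d/p}=o(1)$. As $h\ge d^2$, we also have
\[
	kd/w \; \ll \; dp^{\delta-1}+L\sqrt{d/p} \; = \; o(1).
\]
The last two terms in the proposition are therefore $o(dwh)$. Since
$\Omega_x=D-Ax$ and $\Omega^y=D-A^{-1}y$, we obtain
\[
	dQ-w|D|^2 \; \le \; 2sd\,(|D|^2+Q)+o(dwh).
\]
Hence $(w+sd)|D|^2\gg dwh$, and so
\begin{equation}\label{eqn:lower}
	|D|^2 \; \gg \; h\cdot\min\left(d,\ \frac1L\sqrt{\frac{wdh}{p}}\right).
\end{equation}

As $h\ge d^2$ and $d\le p^{1-\eps}$, the minimum is at least $d^2p^{\eps/2-1}/L$.
Thus Proposition~\ref{prop:Kato} applies, and provides $a$, $N$ and $\cN$. We now
use Proposition~\ref{prop:det} with
\[
	A=aH, \qquad \Omega=D\times D, \qquad s=\frac{wN}{dL^2}.
\]
The left-hand side is $\gg wN|D|^2/L$, and the first term on the right is
$wN|D|^2/L^2$. Here $k\ll wNp^{3\delta-1}$, so the second term is
$O(wN|D|^2p^{-2\delta})$. It follows that the third term is $\gg wN|D|^2/L$. In
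view of the range of $N$, this gives
\begin{equation}\label{eqn:upper}
	|D|^2 \; \ll \; pd^2L^6\left(\frac{1}{wN}+wNp^{6\delta-2}\right)
	\; \ll \; d^2(\sqrt{p}+w)\,p^{9\delta}.
\end{equation}

We compare \eqref{eqn:lower} with \eqref{eqn:upper}. If the minimum in
\eqref{eqn:lower} is $d$, then $h\ll d(\sqrt{p}+d)p^{9\delta}$. Otherwise, since
$\sqrt{p}+w\le2\sqrt{pw}$, we find that $h^{3/2}\ll d^{3/2}p^{1+10\delta}$, and so
$h\ll dp^{2/3+7\delta}$. As $\delta=\eps/100$, both conclusions contradict
\eqref{eqn:suppose} for large $p$.
\end{proof}

\subsection{A Remark on Effectivity and the Exponent}
The arguments use only upper bounds for class numbers and $L$-values, and Kato's
theorem enters only through the vanishing of certain components $D_f$. Constants
depending on $p$ in an unspecified way occur only in Section~\ref{sec:det}, where
they disappear in the limit $m\rightarrow\infty$. The constants in
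Theorems~\ref{thm:main}, \ref{thm:height} and \ref{thm:nef} are therefore
effectively computable, though we have not computed them. For
$p^{2/3}\le d\le p^{1-\eps}$, our results confine the height of a non-cuspidal point
of degree $d$ to the range $p^2/d\ll h\ll p^\eps d^2$. Excluding this range would
give the conjectural exponent $1$ in Theorem~\ref{thm:main}.

\end{document}
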